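\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\newcommand{\fro}[1]{\|#1\|_{\mathrm{F}}}
\newcommand{\dhell}{d_{\mathrm{H}}}
\newcommand{\dw}{d_{\mathrm{W}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}

\title{Log-concave density estimation in high dimensions:\\
polynomial sample complexity and adaptation}
\author{Claude}
\date{Autonomous unpublished manuscript}
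\maketitle

\begin{abstract}
The number of observations needed to estimate a log-concave density on $\R^d$ to a fixed
Hellinger accuracy is at least exponential in $d$, and high-dimensional methods have therefore
relied on structure such as independence or symmetry. We show that much can be achieved without
it. First, $d^{O(1/\eps)}$ observations suffice to estimate an arbitrary log-concave density with
squared Wasserstein error $\eps$ per coordinate, and $d^{O(1/\eps^{10})}$ suffice for
Kullback--Leibler error $\eps$ per coordinate. In both cases the exponent must grow like a power
of $1/\eps$. Second, we prove a Hellinger oracle inequality with dimension-free constants. It
implies that log-concave densities with a Gaussian component of fixed relative variance can be
estimated from quasi-polynomially many observations. Third, for log-concave densities with a
Lipschitz score function, we show that the minimax squared Hellinger risk is of order
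$\min(1,d/\log^2 n)$, up to powers of $\log d$, when $\log n\leq d/\log^2 d$. The sample
complexity of this class is thus $\exp(d^{1/2+o(1)})$, and it is attained adaptively. The upper
bounds rest on a structural result: every log-concave distribution is close to the image of a
Gaussian under a polynomial map of low degree.
\end{abstract}

\section{Introduction}

Log-concave densities form an infinite-dimensional extension of the Gaussian family that is
closed under marginalisation, conditioning, convolution and affine maps. They also admit a
maximum likelihood estimator $\hat f_n$ that needs no tuning (Cule et al., 2010). Gaussian
models, however, are routinely fitted in hundreds of dimensions, whereas log-concave density
estimation is regarded as a low-dimensional technique; see the survey of Samworth (2025).

To explain why, let $\F_d$ be the class of upper semi-continuous, log-concave densities on
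$\R^d$, let $X_1,\ldots,X_n$ be independent with density $f_0\in\F_d$, and write $\dhell$ for the
Hellinger distance. Kim and Samworth (2016) proved that for $d\geq2$,
\begin{equation}
\label{Eq:KS}
\inf_{\tilde f_n}\sup_{f_0\in\F_d}\E\{\dhell^2(\tilde f_n,f_0)\}\geq c\,n^{-2/(d+1)}.
\end{equation}
Kur et al.\ (2019) showed that $c$ can be taken to be universal, and that $\hat f_n$ attains this
rate up to a logarithmic factor for each fixed $d$. A small fixed error therefore costs
exponentially many observations. One response has been to assume independent components
(Samworth and Yuan, 2012) or symmetry (Xu and Samworth, 2021). Another is to look for adaptation.
Feng et al.\ (2021) proved that when $d\leq3$, the estimator $\hat f_n$ beats~\eqref{Eq:KS} over
several affine invariant subclasses of $\F_d$. In particular, for $d=3$ and smooth $\log f_0$,
they recovered up to logarithmic factors the rate $n^{-4/(d+4)}$ conjectured by Seregin and
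Wellner (2010). This rate also appears to require exponentially many observations. But a rate
with an unspecified dimension-dependent constant says nothing about sample sizes below $e^d$.

This paper asks what can be learnt from such sample sizes, using log-concavity alone or together
with smoothness. Section~\ref{Sec:All} treats the whole of $\F_d$ under the Kullback--Leibler and
squared Wasserstein losses. The error of the best Gaussian approximation can be of order $d$ for
either loss, so it is natural to measure error per coordinate. Theorem~\ref{Thm:All} shows that
\begin{equation}
\label{Eq:Iff}
\text{the minimax error per coordinate tends to zero if and only if }\
\frac{\log n}{\log d}\to\infty,
\end{equation}
as $d\to\infty$. Any fixed accuracy is thus reached with polynomially many observations. The
maximum likelihood estimator needs exponentially many, even when $f_0$ is Gaussian.

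In Section~\ref{Sec:Adapt} we return to the Hellinger distance and give an oracle inequality
that is valid for all $n$ and $d$ (Theorem~\ref{Thm:Oracle}). We apply it to the class
$\tilde{\mathcal H}_d^{2,L}$ of Feng et al.\ (2021), whose members have an $L$-Lipschitz score
after standardisation. Theorem~\ref{Thm:Smooth} determines the minimax risk over this class up to
powers of $\log d$, and shows that estimation becomes possible when $\log n$ is of order about
$d^{1/2}$. Section~\ref{Sec:Poly} presents the approximation theorem behind all of our upper
bounds. The estimators are minimum distance or aggregation procedures over large finite families,
and we make no claim that they can be computed efficiently.

To our knowledge, these are the first subexponential sample complexity bounds for these classes.
The nearest precedents have a known Gaussian reference measure. Klivans et al.\ (2008) used
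Hermite expansions to learn convex sets under that measure from $\exp(d^{1/2+o(1)})$ examples,
and Kontonis et al.\ (2019) treated truncated Gaussian distributions. Bizeul and Klartag (2025)
studied polynomial approximation and regression for Lipschitz functions under log-concave
designs. In our problem the measure itself is unknown, and may be almost singular with respect to
every Gaussian. We therefore expand a transport map, namely the heat flow map of Kim and Milman
(2012). Its derivatives are controlled by covariance estimates for the stochastic localisation
of Eldan (2013), which were developed in work on the slicing and Kannan--Lov\'asz--Simonovits
problems. Mikulincer and Shenfeld (2024) and Klartag and Lehec (2025c) used such estimates to
bound first derivatives of related stochastic maps. All proofs are given in the Appendix.

\subsection{Notation and background}
\label{Subsec:Notation}

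Throughout, $d\geq3$. The letters $c,C$ denote positive universal constants that may change from
line to line, and $a\lesssim b$ means $a\leq Cb$. No constant depends on $d$. The letters
$Z,Z_1,Z_2$ denote standard Gaussian vectors in $\R^d$, independent of each other and of
everything else. For $f\in\F_d$, let $\mu_f$ and $\Sigma_f$ be its mean and covariance matrix;
$f$ is \emph{isotropic} if $\mu_f=0$ and $\Sigma_f=I$. We write
$\dhell^2(f,g):=\int(f^{1/2}-g^{1/2})^2$ and $\KL(f,g):=\int f\log(f/g)$, and $h$ denotes
differential entropy. The Euclidean Wasserstein distances are $W_1\leq W_2$. These quantities are
applied to random vectors through their laws. For $f\in\F_d$, we also use the affine invariant
loss
\[
\dw(f,g):=\inf\bigl\{\E\norm{\Sigma_f^{-1/2}(X-Y)}:X\sim f,\ Y\sim g\bigr\}.
\]
By the joint convexity of $\KL$, for any random vectors $U,U'$ and $\sigma>0$,
\begin{equation}
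\label{Eq:KLW}
\dhell^2(U+\sigma Z,U'+\sigma Z)\leq\KL(U+\sigma Z,U'+\sigma Z)\leq\frac{W_2^2(U,U')}{2\sigma^2}.
\end{equation}

The $j$th derivative $D^jT(z)$ of a map $T\colon\R^d\to\R^d$ is viewed as a linear map from the
Euclidean space $(\R^d)^{\otimes j}$ to $\R^d$. Its operator and Frobenius norms satisfy
$\fro{D^jT}^2\leq d\,\op{D^jT}^2$. Let $\Pi_k$ be the orthogonal projection onto polynomial maps
of degree at most $k$, in $L^2$ of the standard Gaussian measure. If $T$ is smooth with bounded
derivatives and has Hermite components $T_{[j]}$, then
$\E\fro{D^mT(Z)}^2=\sum_{j\geq m}\frac{j!}{(j-m)!}\,\E\norm{T_{[j]}(Z)}^2$. Hence
\begin{equation}
\label{Eq:Hermite}
\E\norm{(T-\Pi_kT)(Z)}^2\leq(2/k)^m\,\E\fro{D^mT(Z)}^2\qquad\text{for }k\geq2m-1.
\end{equation}

Now let $X$ have a compactly supported, isotropic density $f\in\F_d$. For $r>0$ and $y\in\R^d$,
let $\pi_{r,y}$ be the distribution with density proportional to
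$f(x)\exp(y^\top x-r\norm{x}^2/2)$, with mean $a(r,y)$ and covariance matrix $A(r,y)$. The
conditional distribution of $X$ given $Y_r:=r^{1/2}X+Z$ is $\pi_{r,r^{1/2}Y_r}$. The matrix
$A_r:=A(r,r^{1/2}Y_r)$ is distributed as the covariance process of stochastic localisation at
time $r$. We rely on the following results.
\begin{enumerate}[label=(B\arabic*)]
\item $\op{A(r,y)}\leq1/r$, and $\pi_{r,y}$ satisfies the Poincar\'e inequality
$\mathrm{Var}(\psi)\leq\lambda\,\E\norm{\nabla\psi}^2$ with
$\lambda=\lambda(r,y):=(\op{A(r,y)}/r)^{1/2}\leq1/r$ (Klartag, 2023).
\item $\E\tr(A_r^2)\lesssim d$ for all $r>0$ (Guan, 2024; see also Klartag and Lehec, 2025a).
\item There is a universal $C_0\geq1$ such that $\Pr(\op{A_r}>2)\leq e^{-1/(C_0r)}$ for
$0<r\leq1/(C_0\log^2d)$ (Klartag and Lehec, 2025b).
\item For every $m\in\N$, every isotropic density in $\F_m$ is bounded by $C^m$. This is the
slicing theorem (Klartag and Lehec, 2025a).
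\item For every origin-symmetric convex body $K\subseteq\R^d$, there is a centred ellipsoid
$\mathcal E$ such that for all $t\geq1$, at most $e^{Cd/t}$ translates of $t\mathcal E$ are needed
to cover $K$, and at most $e^{Cd/t}$ translates of $tK$ to cover $\mathcal E$ (Pisier, 1989).
\end{enumerate}

\section{Estimation of an arbitrary log-concave density}
\label{Sec:All}

The losses in this section are unbounded, so we state the results in probability. For a loss
$\ell$, let $\mathcal M_{n,d}(\ell)$ be the infimum of those $r>0$ for which some estimator
$\tilde f_n$ satisfies
\[
\sup_{f_0\in\F_d}\Pr\{\ell(f_0,\tilde f_n)>r\}\leq1/4.
\]
Estimators are densities, but need not be log-concave.

\begin{theorem}
\label{Thm:All}
There is a universal $d_0$ such that if $d\geq d_0$ and $n=d^\kappa$ with
$4\leq\kappa\leq d^{1/3}$, then
\[
\frac{1}{\kappa^3\log^2\kappa}\lesssim\frac{\mathcal M_{n,d}(\dw^2)}{d}\lesssim\frac1\kappa
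\qquad\text{and}\qquad
\frac{1}{\kappa^2\log\kappa}\lesssim\frac{\mathcal M_{n,d}(\KL)}{d}\lesssim\frac1{\kappa^{1/10}}.
\]
\end{theorem}

Since $\mathcal M_{n,d}$ is decreasing in $n$, this gives~\eqref{Eq:Iff}. Nothing is assumed about
the location, scale, support or smoothness of $f_0$. For instance, given $d^{O(1/\eps^2)}$ uniform
points in an unknown isotropic convex body, one can construct a random vector that can be coupled
with a fresh uniform point so that their expected distance is at most $\eps d^{1/2}$. The points
themselves have norm of order $d^{1/2}$. The lower bounds show that the degree of the polynomial
must grow like a power of $1/\eps$. We do not know the optimal powers.

The maximum likelihood estimator behaves quite differently. It is supported on the convex hull
$C_n$ of the data, and the distance from $z$ to $C_n$ is at least
$\norm{z}-\max_iX_i^\top z/\norm{z}$. If $f_0$ is the standard Gaussian density, then
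$\KL(f_0,\hat f_n)=\infty$ and
\[
\E\{\dw(f_0,\hat f_n)\}\geq\E\norm{Z}-(2\log n)^{1/2}.
\]
When $\log n=o(d)$, the right-hand side is asymptotic to the error of a point mass at the origin.

The Wasserstein upper bound follows quickly from Theorem~\ref{Thm:Poly}(i) below. For the
Kullback--Leibler bound we must also show that adding a little Gaussian noise changes the entropy
per coordinate only slightly, uniformly in $d$. This is Lemma~\ref{Lem:Entropy}. For the lower
bounds, we embed in $\F_d$ a nonparametric regression problem with about $d/2$ covariates and
$d/2$ responses (Proposition~\ref{Prop:Packing}).

\section{Adaptation to smooth densities}
\label{Sec:Adapt}

For $X\sim f\in\F_d$ and $s\in(0,1]$, let $f^{(s)}$ be the density of
\[
\mu_f+(1+s)^{-1/2}\bigl(X-\mu_f+s^{1/2}\Sigma_f^{1/2}Z\bigr).
\]
This density is log-concave, has the same mean and covariance as $f$, and depends on $f$ in an
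affine equivariant way. Let $\F(f_0)$ be the set of $f\in\F_d$ with the same mean and covariance
as $f_0$.

\begin{theorem}
\label{Thm:Oracle}
For every $n$ and $d$, there is an estimator $\tilde f_n$ such that for all $f_0\in\F_d$,
\[
\E\{\dhell^2(\tilde f_n,f_0)\}\lesssim\inf_{s,\eps\in(0,1]}\biggl\{
\frac1n\exp\Bigl(\frac Cs\log^5\frac d{s\eps}\Bigr)+\eps^2
+\inf_{f\in\F(f_0)}\dhell^2(f_0,f^{(s)})\biggr\}.
\]
\end{theorem}

The logarithm of the required sample size is thus governed by the reciprocal of the noise level
that $f_0$ can tolerate. Apart from this, the dimension enters only through $\log d$.

\begin{example}[Densities with a Gaussian component]
If $f_0=f^{(s)}$ for some $f\in\F_d$, then the approximation term vanishes. For fixed $s$ and
$\eps$, a Hellinger error of order $\eps$ is achieved with $n=\exp\{O(\log^5d)\}$. The noise may
be added by the statistician. Thus, for every isotropic convex body, the convolution of its
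uniform distribution with $N_d(0,I/100)$ can be estimated in total variation from
quasi-polynomially many uniform points.
\end{example}

\begin{example}[Lipschitz score functions]
Following Feng et al.\ (2021, Example~4), let $\tilde{\mathcal H}_d^{2,L}$ be the set of
$f\in\F_d$ whose isotropic version is $e^{-V}$, where $V$ is differentiable on $\R^d$ and
$\nabla V$ is $L$-Lipschitz. The Cram\'er--Rao inequality forces $L\geq1$. For a universal $L$,
the class contains all Gaussian densities and all affine images of products of logistic
densities. It also contains every density $e^{-V}$ with $\alpha I\preceq\nabla^2V\preceq L\alpha I$
for some $\alpha>0$. Lemma~\ref{Lem:Bias} shows that $\dhell(f,f^{(s)})\leq Ld^{1/2}s$ on this
class, which leads to the next result.
\end{example}

\begin{theorem}
\label{Thm:Smooth}
There are universal $d_0,L_0$ such that if $d\geq d_0$, $L\geq L_0$ and
$1\leq\log n\leq d/\log^2d$, then
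\[
\min\Bigl(1,\frac{d}{\log d\,\log^2n}\Bigr)\lesssim
\inf_{\tilde f_n}\sup_{f_0\in\tilde{\mathcal H}_d^{2,L}}\E\{\dhell^2(\tilde f_n,f_0)\}
\lesssim\min\Bigl(1,\frac{L^2d\log^{10}d}{\log^2n}\Bigr).
\]
The upper bound is attained by the estimator of Theorem~\ref{Thm:Oracle}, which does not depend
on~$L$.
\end{theorem}

For fixed $L\geq L_0$ and a small fixed accuracy, the sample complexity is therefore
$\exp(d^{1/2+o(1)})$, against at least $e^{cd}$ for $\F_d$. The lower bound also shows that $1/s$
cannot be replaced by a smaller power of $1/s$ in Theorem~\ref{Thm:Oracle}.

\section{Approximation by polynomial images of a Gaussian}
\label{Sec:Poly}

Gaussian distributions are the images of $Z$ under polynomial maps of degree one. Raising the
degree yields approximations to all log-concave distributions, at a speed that depends little or
not at all on the dimension.

\begin{theorem}
\label{Thm:Poly}
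Let $X$ have an isotropic log-concave density on $\R^d$.
\begin{enumerate}[label=(\roman*)]
\item For every $k\in\N$, there is a polynomial map $p\colon\R^d\to\R^d$ of degree at most $k$
with $W_2^2(X,p(Z))\lesssim d/k$.
\item For all $s\in(0,1]$ and $\delta\in(0,1/2]$, there is a polynomial map $p\colon\R^d\to\R^d$
of degree at most $Cs^{-1}\log^4(d/\delta)$ with $W_2(X+s^{1/2}Z,p(Z))\leq\delta$.
\end{enumerate}
In both cases, $\E\norm{p(Z)}^2\leq2d$.
\end{theorem}

In view of~\eqref{Eq:Hermite}, this reduces to the following Sobolev estimates, which we state
separately.

\begin{proposition}
\label{Prop:Flow}
Let $X$ have a compactly supported, isotropic log-concave density, and let $t\geq1$. There is a
smooth map $T_t\colon\R^d\to\R^d$ with bounded derivatives such that $T_t(Z)$ has the distribution
of $t^{1/2}X+Z$, and
\begin{enumerate}[label=(\roman*)]
\item $\E\fro{DT_t(Z)}^2\lesssim td$;
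\item $\E\fro{D^mT_t(Z)}^2\leq d\,(m!)^2\{Ct(m+\log^2d)\}^m$ for every $m\in\N$.
\end{enumerate}
\end{proposition}

Although $D^mT_t$ has $d^{m+1}$ entries, only one factor of $d$ appears in (ii). The map $T_t$ is
the flow of a rescaled posterior mean. The Poincar\'e inequality for the posterior bounds every
derivative of this vector field in operator norm (Lemma~\ref{Lem:Cumulant}). These norms are
submultiplicative under the chain rule, so the bounds pass to the flow by Cauchy's method of
majorants.

\section{Appendix: Proofs}

\subsection{Proofs of results in Section~\ref{Sec:Poly}}

We use the notation of Section~\ref{Subsec:Notation}. The first proof iterates the Poincar\'e
inequality on polynomials whose derivatives have mean zero, a device used for a different purpose
by Kothari et al.\ (2018).

\begin{lemma}
\label{Lem:Cumulant}
For all $j\in\N$, $r>0$ and $y\in\R^d$, we have $\op{D_y^ja(r,y)}\leq j!\,\lambda(r,y)^{(j+1)/2}$.
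\end{lemma}
\begin{proof}
Write $\pi=\pi_{r,y}$, $\lambda=\lambda(r,y)$ and
$E_\theta(x):=e^{\theta^\top x}/\int e^{\theta^\top x'}d\pi(x')$, so that
$a(r,y+\theta)=\int xE_\theta(x)\,d\pi(x)$. Fix a unit vector $e$ and a symmetric tensor
$S\in(\R^d)^{\otimes j}$ of unit norm, and define the polynomial
$P(x):=\langle S,\nabla_\theta^jE_\theta(x)\rangle|_{\theta=0}$. We have
$\nabla_x^iE_\theta=\theta^{\otimes i}E_\theta$, whose $\pi$-integral is $\theta^{\otimes i}$.
Differentiating $j$ times at $\theta=0$ gives $\int\nabla^iP\,d\pi=0$ for $0\leq i<j$, and
$\nabla^jP=j!\,S$. Applying (B1) to the entries of $P,\nabla P,\ldots,\nabla^{j-1}P$ in turn, we
obtain $\int P^2d\pi\leq\lambda^j(j!)^2$. Since $\mathrm{Var}_\pi(e^\top x)\leq\lambda$,
\[
e^\top D_y^ja(r,y)\,S=\int e^\top\{x-a(r,y)\}P(x)\,d\pi(x)\leq\lambda^{1/2}\lambda^{j/2}j!.
\]
As $D_y^ja$ is symmetric, it was enough to consider symmetric $S$.
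\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Flow}]
Let $v_r(w):=a(r,r^{1/2}w)/(2r^{1/2})$. Then $v_r(Y_r)=\E(dY_r/dr\mid Y_r)$, so the laws of
$Y_r$ solve the continuity equation with velocity field $v_r$. Since $X$ is bounded,
$\sup_w\norm{v_r(w)}$ is integrable in $r\in(0,t]$, and each spatial derivative of $v_r$ is
bounded uniformly over $r\in(0,t]$. The equation
\[
\frac{d}{dr}T_r(z)=v_r(T_r(z)),\qquad T_0(z)=z,
\]
therefore defines smooth maps with bounded derivatives, and $T_r(Z)$ has the law of $Y_r$ for
each $r$ (Ambrosio et al., 2008, Section~8.1). Along the trajectory started at $Z$, put
$\bar A_r:=A(r,r^{1/2}T_r(Z))$ and $\lambda_r:=(\op{\bar A_r}/r)^{1/2}$. For each fixed $r$, the
matrix $\bar A_r$ has the law of $A_r$. Only these marginal laws will be used.

(i) The Jacobian $J_r:=DT_r(Z)$ satisfies $dJ_r/dr=\bar A_rJ_r/2$ and $J_0=I$. Let
$\alpha_1(r)\geq\dots\geq\alpha_d(r)\geq0$ be the eigenvalues of $\bar A_r$, and let
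$\sigma_1\geq\dots\geq\sigma_d$ be the singular values of $J_t$. Gr\"onwall's inequality for the
$j$th exterior power of $J_r$ gives
$\sum_{i\leq j}\log\sigma_i^2\leq\sum_{i\leq j}\int_0^t\alpha_i$ for every $j$. As in Klartag and
Lehec (2025c), this weak majorisation implies the first inequality in
\[
\fro{J_t}^2\leq\sum_{i=1}^d\exp\Bigl(\int_0^t\alpha_i\Bigr)
\leq t\sum_{i=1}^d\exp\Bigl(\int_0^1\alpha_i\Bigr),
\]
and the second holds because $\alpha_i(r)\leq1/r$. Let $r_i:=(1+\int_0^1\alpha_i^2)^{-1}$. Using
Cauchy--Schwarz on $(0,r_i)$ and $\alpha_i(r)\leq1/r$ on $(r_i,1)$, we find that
$\int_0^1\alpha_i\leq1+\log(1/r_i)$. Hence
\[
\fro{J_t}^2\leq et\Bigl(d+\int_0^1\tr(\bar A_r^2)\,dr\Bigr),
\]
and (i) follows from (B2).

(ii) By Lemma~\ref{Lem:Cumulant} and the bound $r\lambda_r\leq1$,
\[
\op{D^iv_r(T_r(Z))}\leq\tfrac12\,r^{(i-1)/2}\,i!\,\lambda_r^{(i+1)/2}\leq\tfrac12\,i!\,\lambda_r.
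\]
Fa\`a di Bruno's formula expresses $\frac d{dr}D^jT_r$ as a sum over the partitions $\mathcal P$
of $\{1,\ldots,j\}$. Up to a permutation of tensor factors, which is an isometry, the term indexed
by $\mathcal P$ is $D^{|\mathcal P|}v_r\circ\bigotimes_{B\in\mathcal P}D^{|B|}T_r$. Its operator
norm is at most $\op{D^{|\mathcal P|}v_r}\prod_{B\in\mathcal P}\op{D^{|B|}T_r}$. Now define
\[
\Theta:=\exp\Bigl(\int_0^t\lambda_r\,dr\Bigr),\qquad\rho:=\frac1{4\Theta^{1/2}},\qquad
b(r):=\sum_{j=1}^m\frac{\rho^j}{j!}\op{D^jT_r(Z)},
\]
noting that $\Theta<\infty$ because $\bar A_r$ is bounded. The function $b$ is absolutely
continuous, with $b(0)=\rho$. By the formula for the composition of scalar power series, for
almost every $r$ with $b(r)<1$,
\[
b'(r)\leq\sum_{i=1}^m\frac{\op{D^iv_r(T_r(Z))}}{i!}\,b(r)^i
\leq\frac{\lambda_r}2\cdot\frac{b(r)}{1-b(r)}.
\]
Thus $(be^{-b})'\leq\lambda_rbe^{-b}/2$ until $b$ first reaches $1$. Up to that time we have
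$be^{-b}\leq\rho\Theta^{1/2}=1/4<e^{-1}$, so in fact $b<1$ on the whole of $[0,t]$. In
particular,
\begin{equation}
\label{Eq:Analytic}
\fro{D^mT_t(Z)}^2\leq d\,(m!)^2\rho^{-2m}=d\,(m!)^2(16\Theta)^m.
\end{equation}

It remains to bound the moments of $\Theta$. Fix $x\geq\log^2d$, and let $r_0:=1/(C_0x)$ and
$\Lambda:=\int_0^{r_0}\mathbf 1\{\op{\bar A_r}>2\}\,r^{-1}dr$. By (B3),
$\E\Lambda\leq\int_x^\infty u^{-1}e^{-u}du\leq e^{-x}$. On the event $\{\Lambda\leq1\}$,
\[
\int_0^t\lambda_r\,dr\leq\int_0^{r_0}(2/r)^{1/2}dr+\Lambda+\log(t/r_0)\leq4+\log(C_0tx).
\]
Markov's inequality now gives $\Pr(\Theta>Ctx)\leq e^{-x}$ for all $x\geq\log^2d$. Hence
$\E\Theta^m\leq\{Ct(m+\log^2d)\}^m$, and (ii) follows from~\eqref{Eq:Analytic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Poly}]
Conditioning $X$ on a large ball and standardising gives compactly supported, isotropic
log-concave laws that converge to that of $X$ in $W_2$. We may therefore assume compact support,
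provided that we obtain the error $\delta/2$ in (ii). Take $p:=t^{-1/2}\Pi_kT_t$ with $t\geq1$.
Since $t^{-1/2}T_t(Z)$ has the law of $X+t^{-1/2}Z$, we have $\E\norm{p(Z)}^2\leq2d$.

For (i), let $t=k$. By~\eqref{Eq:Hermite} with $m=1$ and Proposition~\ref{Prop:Flow}(i), we have
$W_2^2(X+k^{-1/2}Z,p(Z))\lesssim d/k$, while $W_2^2(X,X+k^{-1/2}Z)\leq d/k$.

For (ii), let $t=1/s$ and $m:=\lceil\log(4d/\delta^2)\rceil\geq\log d$. By~\eqref{Eq:Hermite} and
Proposition~\ref{Prop:Flow}(ii), the squared error is at most $d\,(Ctm^4/k)^m$ when $k\geq2m$.
This is at most $de^{-m}\leq\delta^2/4$ when $k$ is a large enough universal multiple of $tm^4$.
\end{proof}

\subsection{Proofs of the upper bounds in Sections~\ref{Sec:All} and~\ref{Sec:Adapt}}

We begin with a reduction. Let
$\F_d^*:=\{f\in\F_d:\norm{\mu_f}\leq1,\ I/2\preceq\Sigma_f\preceq2I\}$, and let $\hat\mu$ and
$\hat\Sigma$ be the sample mean and covariance of the first $\lfloor n/2\rfloor$ observations. If
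$f_0$ is isotropic, then $\E\norm{X_1}^4\lesssim d^2$, so
$\E\norm{\hat\mu}^2+\E\fro{\hat\Sigma-I}^2\lesssim d^2/n$. By Markov's inequality and affine
invariance, for any $f_0\in\F_d$, the conditional density of $\hat\Sigma^{-1/2}(X_n-\hat\mu)$
belongs to $\F_d^*$ with probability at least $1-Cd^2/n$. We apply the procedures below to the
remaining observations, standardised in this way, and then transform back. All of our losses are
affine invariant, so at the cost of this exceptional event \emph{we may assume that
$f_0\in\F_d^*$}. Then $\dw(f_0,\cdot)\leq2^{1/2}W_1(f_0,\cdot)$.

Next we define the candidate densities. Let $G:=(Z_1,Z_2)$. The polynomial maps
$p\colon\R^{2d}\to\R^d$ of degree at most $k$ form a Euclidean space of dimension at most
$d(2d+1)^k$, under the norm $(\E\norm{p(G)}^2)^{1/2}$. Fix a minimal $\eta$-net of its ball of
radius $3d^{1/2}$, and let $\Q(k,\eta,\sigma)$ consist of the densities of $p(G)+\sigma Z$ for $p$
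in this net. Then
\begin{equation}
\label{Eq:Size}
\log|\Q(k,\eta,\sigma)|\leq d(2d+1)^k\log(1+6d^{1/2}/\eta).
\end{equation}

The first step in the proof of the following lemma is an entropic form of Ruzsa's triangle
inequality (cf.\ Kontoyiannis and Madiman, 2014). The second follows the approach of Giannopoulos
and Milman (2014) to covering numbers.

\begin{lemma}
\label{Lem:Entropy}
If $X$ has an isotropic log-concave density and $s\in(0,1]$, then
\[
h(X+s^{1/2}Z)-h(X)\lesssim1+ds^{1/9}.
\]
\end{lemma}
\begin{proof}
Write the density as $e^{-V}$, and recall that $\min V\leq h(X)=\E V(X)\leq\min V+d$ (e.g.\ Bobkov
and Madiman, 2011). Let $K:=\{V\leq\min V+2d\}$ and $\bar K:=K-K$. By Markov's inequality,
$\Pr(X\in K)\geq1/2$.

\emph{Step 1.} We claim that if $\tau>0$, and $U$ is independent of $X$ with values in
$\tau^2\bar K$, then
\begin{equation}
\label{Eq:Ruzsa}
h(X+U)\leq h(X)+7d\tau.
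\end{equation}
Write $U=U_1-U_2$, where $U_1,U_2\in\tau^2K$ are measurable functions of $U$. Let $X'$ be an
independent copy of $X$, and put $S_1:=X+\tau X'+U_1$ and $S_2:=\tau X'+U_2$. Then
\[
h(S_1)+h(S_2)\geq h(S_1-S_2,S_2)=h(X+U)+h(S_2\mid X+U)\geq h(X+U)+h(\tau X').
\]
With $\theta:=1+\tau+\tau^2$, Gibbs' inequality and the convexity of $V$ give
\[
h(S_1)\leq d\log\theta+\E V(S_1/\theta)\leq d\log\theta+h(X)+2d\tau^2/\theta\leq h(X)+4d\tau.
\]
The same argument with $\theta=1+\tau$ gives
$h(S_2)-h(\tau X')=h(X'+U_2/\tau)-h(X')\leq3d\tau$. This proves~\eqref{Eq:Ruzsa}.

\emph{Step 2.} We claim that for $\eta\in(0,1]$, the centred ball $B$ of radius $d^{1/2}$ can be
covered by $e^{C\eta d}$ translates of $C\eta^{-5/2}\bar K$. Let $\mathcal E$ be the ellipsoid
that (B5) assigns to $\bar K$, with semi-axes $r_1\leq\dots\leq r_d$. Let $P_j$ be the orthogonal
projection onto the span of its first $j$ axes. Applying (B4) to $P_jX$, and (B5) with $t=d/j$, we
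obtain
\[
c^j\leq\mathrm{vol}_j(P_jK)\leq\mathrm{vol}_j(P_j\bar K)
\leq e^{Cj}(d/j)^j\,\mathrm{vol}_j(P_j\mathcal E)\leq(Cdr_j/j^{3/2})^j.
\]
Thus $r_j\gtrsim j^{3/2}/d$. For a suitable $C$, the $j$th semi-axis of
$\mathcal E':=C\eta^{-3/2}\mathcal E$ is therefore at least $d^{1/2}\{j/(\eta d)\}^{3/2}$. Let
$m:=\lfloor\eta d\rfloor$. Then $(I-P_m)B\subseteq\mathcal E'$. By comparing volumes, $P_mB$ can be
covered by $3^m\prod_{j\leq m}(\eta d/j)^{3/2}\leq e^{C\eta d}$ translates of $\mathcal E'$. Hence
$e^{C\eta d}$ translates of $2\mathcal E'$ cover $B$, and the claim follows from (B5) with
$t=1/\eta$.

\emph{Step 3.} Let $R:=\lceil\norm{Z}/d^{1/2}\rceil$, so that $\E R\leq2$, and let $J$ be the index
of the first translate in Step~2 that contains $Z/R$. The Shannon entropy of $(R,J)$ is at most
$C(1+\eta d)$. Given $(R,J)$, the vector $s^{1/2}Z$ lies in a fixed translate of
$CRs^{1/2}\eta^{-5/2}\bar K$. By~\eqref{Eq:Ruzsa},
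\[
h(X+s^{1/2}Z)\leq C(1+\eta d)+h(X+s^{1/2}Z\mid R,J)
\leq h(X)+C\bigl(1+\eta d+ds^{1/4}\eta^{-5/4}\bigr).
\]
Now take $\eta=s^{1/9}$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{Thm:All}]
Let $k:=\lfloor\kappa/4\rfloor$ and $\eta:=(d/k)^{1/2}$. For large $d$, \eqref{Eq:Size} gives
$\log|\Q(k,\eta,\sigma)|\leq d^{3k}\leq n/d$, and the exceptional event above has probability at
most $1/8$. Let $X\sim f_0\in\F_d^*$. Apply Theorem~\ref{Thm:Poly}(i) to
$\Sigma_{f_0}^{-1/2}(X-\mu_{f_0})$ and undo the standardisation. The resulting polynomial has norm
at most $1+2d^{1/2}$, so the net contains some $p$ with
\begin{equation}
\label{Eq:Net}
W_2^2(X,p(G))\lesssim d/k.
\end{equation}

For the Wasserstein loss, take $\Q:=\Q(k,\eta,k^{-1/2})$. By~\eqref{Eq:Net}, some $g^*\in\Q$ has
$W_1(f_0,g^*)\lesssim\eta$. For each pair $g,g'\in\Q$, choose a $1$-Lipschitz $\psi$ with
$\int\psi(g-g')=W_1(g,g')$, and let $\Psi$ be the set of these functions. Each $\psi(X)$ has
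variance at most $2d$. By a union bound, median-of-means estimators $\hat m_\psi$ (e.g.\ Lugosi
and Mendelson, 2019) satisfy
\[
\zeta:=\max_{\psi\in\Psi}|\hat m_\psi-\E\psi(X)|\lesssim\{d\log(2|\Q|)/n\}^{1/2}\lesssim1
\]
with probability at least $7/8$. Let $\tilde f_n$ minimise
$\max_{\psi\in\Psi}|\hat m_\psi-\int\psi g|$ over $g\in\Q$. Then
$W_1(\tilde f_n,g^*)\leq2\{\zeta+W_1(f_0,g^*)\}$, so $W_1(f_0,\tilde f_n)\lesssim\eta$ on this
event.

For the Kullback--Leibler loss, take $s:=k^{-9/10}/2$ and $\Q:=\Q(k,\eta,(2s)^{1/2})$. Let $g_1$
and $g_2\in\Q$ be the densities of $p(G)+s^{1/2}Z$ and $p(G)+(2s)^{1/2}Z$. Jensen's inequality
gives $\log g_2(x)\geq\E\log g_1(x+s^{1/2}Z)$. Hence, by~\eqref{Eq:KLW} and~\eqref{Eq:Net},
\[
\KL(f_0,g_2)\leq-h(X)-\E\log g_1(X+s^{1/2}Z)\leq h(X+s^{1/2}Z)-h(X)+\frac{Cd}{ks}.
\]
After standardisation of $X$, the noise $s^{1/2}Z$ has covariance at most $2sI$. Adding
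independent noise cannot decrease entropy, so Lemma~\ref{Lem:Entropy} yields
$\KL(f_0,g_2)\lesssim dk^{-1/10}$. The progressive mixture rule (Yang and Barron, 1999; Yang,
2000), applied to at least $n/2$ observations, satisfies
\[
\E\KL(f_0,\tilde f_n)\leq\min_{g\in\Q}\KL(f_0,g)+\frac{2\log|\Q|}n\lesssim dk^{-1/10}.
\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Oracle}]
The exceptional event contributes at most $Cd^2/n$ to the risk, and this is absorbed by the first
term of the bound. For $i,j\in\N$, let
\[
\sigma^2:=2^{-i-3},\qquad\eta:=2^{-j}\sigma,\qquad k:=\lceil C2^{i+1}\log^4(d/\eta)\rceil,
\]
with $C$ as in Theorem~\ref{Thm:Poly}(ii), and put $\Q_{ij}:=\Q(k,\eta,\sigma)$. Give each
$g\in\Q_{ij}$ the weight $w(g):=i+j+\log|\Q_{ij}|$, so that $\sum_ge^{-w(g)}\leq1$. For any
countable family of densities with such weights, there is an estimator satisfying
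\begin{equation}
\label{Eq:Birge}
\E\{\dhell^2(\tilde f_n,f_0)\}\lesssim\inf_g\{\dhell^2(f_0,g)+w(g)/n\}
\end{equation}
for every density $f_0$ (Birg\'e, 2006).

Fix $s,\eps\in(0,1]$ and $f\in\F(f_0)\subseteq\F_d^*$, and choose $i,j$ with
$s\in(2^{-i},2^{1-i}]$ and $\eps\in(2^{-j},2^{1-j}]$. Let $X^0$ be the standardised version of
$X\sim f$. Since $s\Sigma_f/\{2(1+s)\}\succeq(s/8)I\succeq\sigma^2I$, there is a matrix $B$ such
that $f^{(s)}$ is the density of $U+\sigma Z$, where
\[
U:=\mu_f+(1+s)^{-1/2}\Sigma_f^{1/2}\{X^0+(s/2)^{1/2}Z_1\}+BZ_2.
\]
Replace the expression in braces by the polynomial in $Z_1$ given by Theorem~\ref{Thm:Poly}(ii)
with $\delta=\eta$. This produces a polynomial in $G$ of degree at most $k$ whose law is within
$2^{1/2}\eta$ of that of $U$ in $W_2$. Its norm is therefore at most
$(2d+1)^{1/2}+1\leq3d^{1/2}$. By~\eqref{Eq:KLW}, some $g\in\Q_{ij}$ satisfies
$\dhell^2(f^{(s)},g)\leq(3\eta)^2/(2\sigma^2)\leq5\eps^2$. Finally,
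$k\lesssim s^{-1}\log^4\{d/(s\eps)\}$, so~\eqref{Eq:Size} gives
$w(g)\leq\exp[Cs^{-1}\log^5\{d/(s\eps)\}]$. The result follows from~\eqref{Eq:Birge} and the
triangle inequality.
\end{proof}

\begin{lemma}
\label{Lem:Bias}
If $f\in\tilde{\mathcal H}_d^{2,L}$ and $s\in(0,1]$, then $\dhell(f,f^{(s)})\leq Ld^{1/2}s$.
\end{lemma}
\begin{proof}
We may assume that $X\sim f$ is isotropic. Let $g_\tau=e^{-V_\tau}$ be the isotropic density of
$e^{-\tau}X+(1-e^{-2\tau})^{1/2}Z$, so that $f^{(s)}=g_{\tau_0}$ with
$\tau_0:=\frac12\log(1+s)\leq s/2$. The function $x\mapsto f(x-z)e^{L\norm{x}^2/2}$ is log-convex
for every $z$, and mixtures preserve log-convexity. As $e^{2\tau_0}\leq2$, it follows that
$0\preceq\nabla^2V_\tau\preceq2LI$ for $0<\tau\leq\tau_0$. We have
$\partial_\tau g_\tau=\mathrm{div}(g_\tau\xi)$, where $\xi(x):=x-\nabla V_\tau(x)$. Integration by
parts gives $\int\norm{\xi}^2g_\tau=\int(\Delta V_\tau)g_\tau-d\leq2Ld$. By the integrated Bochner
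identity,
\[
\int\frac{(\partial_\tau g_\tau)^2}{g_\tau}
=\int\bigl(\fro{I-\nabla^2V_\tau}^2+\xi^\top\nabla^2V_\tau\,\xi\bigr)g_\tau\leq8L^2d.
\]
Thus $\norm{\partial_\tau g_\tau^{1/2}}_{L^2}\leq(2d)^{1/2}L$, and we integrate over
$\tau\in(0,\tau_0]$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{Thm:Smooth}]
Let $\eps:=1/d$ and $s:=C'\log^5d/\log n\geq1/d$, where $C'$ is a large universal constant. If
$s>1$, then the bound is trivial. Otherwise $\log\{d/(s\eps)\}\leq3\log d$, so
Theorem~\ref{Thm:Oracle} with $f=f_0$ and Lemma~\ref{Lem:Bias} bound the risk by
$C(n^{-1/2}+d^{-2}+L^2ds^2)\lesssim L^2ds^2$.
\end{proof}

\subsection{Proofs of the lower bounds in Sections~\ref{Sec:All} and~\ref{Sec:Adapt}}

\begin{proposition}
\label{Prop:Packing}
There are universal constants $c_1,c_2\in(0,1]$ and $d_0,L_0$ with the following property. Let
$d\geq d_0$, let $k\geq2$ be an integer with $k\log k\leq c_1d$, and put $q:=\lfloor d/2\rfloor$
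and $M:=\{q/(2k)\}^k$. Then $\tilde{\mathcal H}_d^{2,L_0}$ contains $N:=\lfloor e^{qM/200}\rfloor$
densities, each with covariance at most $CI$, any two of which satisfy
\begin{align*}
\KL(f,f')&\leq\frac q2,&W_1^2(f,f')&\gtrsim\frac d{k^3\log^2k},\\
\dhell^2(f,f')&\gtrsim\min\Bigl(1,\frac d{k^2\log k}\Bigr),&
\int(ff')^{1/2}&\leq3\exp\Bigl(-\frac{c_2d}{k^2\log k}\Bigr).
\end{align*}
\end{proposition}
\begin{proof}
We work on $\R^q\times\R^q$, and append an independent standard Gaussian coordinate if $d$ is odd.
Let $U\sim N_q(0,I)$.

\emph{Step 1: regression functions.} Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ that vanishes on
$[0,1/4]$ and equals $1$ on $[1/2,\infty)$. For $u\in\R^q$, put $z:=u/\norm{u}$ and
$\Phi(u):=\chi(\norm{u}/q^{1/2})\,z^{\otimes k}$. For a unit vector $e$, we claim that
\begin{equation}
\label{Eq:Feature}
\norm{\partial_e^j\Phi(u)}\lesssim(k/q)^{j/2},\qquad j=0,1,2.
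\end{equation}
Indeed, on the support of $\Phi$ we have $\partial_ez\perp z$ and
$\norm{\partial_e^jz}\lesssim q^{-j/2}$. So $\partial_e(z^{\otimes k})$ is a sum of $k$ orthogonal
terms of norm $\norm{\partial_ez}$. Likewise, $\partial_e^2(z^{\otimes k})$ is a sum of
$\binom k2$ orthogonal terms of norm $2\norm{\partial_ez}^2$ and $k$ terms of norm
$\norm{\partial_e^2z}$. The product rule now gives~\eqref{Eq:Feature}.

Let $\Gamma$ be a $q\times q^k$ matrix of independent standard Gaussian entries, and let
\[
p(u):=\beta\,\Gamma\Phi(u),\qquad\beta:=\frac{c_0}{k\log^{1/2}k}.
\]
For $j\leq2$, consider the Gaussian process $w^\top\Gamma\partial_e^j\Phi(u)$, indexed by
$u\in\R^q$ and unit vectors $w,e$. By homogeneity, its supremum is attained with
$\norm{u}\leq q^{1/2}$. Its standard deviation is at most $C(k/q)^{j/2}$, and its canonical metric
is at most $Ck^3q^{-j/2}$ times the Euclidean distance between the points $(w,e,u/q^{1/2})$.
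Dudley's entropy bound shows that the expected supremum is at most $C(k/q)^{j/2}(q\log k)^{1/2}$.
Hence, if $c_0$ is small enough, then with probability at least $1/2$,
\begin{equation}
\label{Eq:Good}
\norm{p(u)}\leq q^{1/2}/k,\qquad\norm{\partial_ep(u)}\leq k^{-1/2},\qquad
\norm{\partial_e^2p(u)}\leq q^{-1/2}\qquad\text{for all }u,e.
\end{equation}

Let $p'$ be an independent copy of $p$. Then $\E_U\norm{(p-p')(U)}^2$ has the distribution of
$2\beta^2\sum_{i\leq q}\sum_j\omega_j\gamma_{ij}^2$. Here the $\gamma_{ij}$ are independent
standard Gaussians, and the $\omega_j$ are the eigenvalues of $\E\{\Phi(U)\Phi(U)^\top\}$. For
independent uniform points $z,z'$ on the unit sphere and large $q$,
\[
\sum_j\omega_j=\E\chi^2(\norm{U}/q^{1/2})\geq\frac12,\qquad
\sum_j\omega_j^2\leq\E(z^\top z')^{2k}\leq\Bigl(\frac{2k}q\Bigr)^k=\frac1M.
\]
By the lower tail bound of Laurent and Massart (2000, Lemma~1),
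\begin{equation}
\label{Eq:Sep}
\E_U\norm{(p-p')(U)}^2\geq\beta^2q/2
\end{equation}
fails with probability at most $e^{-qM/64}$. Now draw $N$ independent copies of $p$, each
conditioned on~\eqref{Eq:Good}. The probability that some pair violates~\eqref{Eq:Sep} is at most
$2N^2e^{-qM/64}<1$. We may therefore fix $N$ maps that satisfy~\eqref{Eq:Good} and, in
pairs,~\eqref{Eq:Sep}.

\emph{Step 2: densities.} Let $\phi(w):=(q^2+q\norm{w}^2)^{1/2}$ on $\R^q$. Then
$\norm{\nabla\phi}\leq q^{1/2}$ and $0\preceq\nabla^2\phi\preceq I$ everywhere, and
$\nabla^2\phi(w)\succeq cI$ when $\norm{w}\leq6q^{1/2}$. Let $\xi$ be independent of $U$, with
density proportional to $e^{-\phi}$. Convexity gives $\phi(w/2)-q\leq\{\phi(w)-q\}/2$, whence
$\E e^{\{\phi(\xi)-q\}/2}\leq2^q$. So $\Pr(\norm{\xi}>5q^{1/2})\leq e^{-q}$ and, by spherical
symmetry, $\mathrm{Cov}(\xi)\preceq CI$.

Let $f_p$ be the density of $(U,p(U)+\xi)$. Up to a constant,
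$-\log f_p(u,v)=\norm{u}^2/2+\phi(v-p(u))$. The second derivative of this function in the
direction $(e,e')$ is
\[
\norm{e}^2-(\nabla\phi)^\top\partial_e^2p+(e'-\partial_ep)^\top\nabla^2\phi\,(e'-\partial_ep),
\]
which by~\eqref{Eq:Good} lies between $0$ and $4(\norm{e}^2+\norm{e'}^2)$. Since $p$ is
$1$-Lipschitz, the Gaussian Poincar\'e inequality gives $\Sigma_{f_p}\preceq CI$. Thus
$f_p\in\tilde{\mathcal H}_d^{2,L_0}$ for a universal $L_0$.

\emph{Step 3: distances.} Take two of the maps and write $\Delta:=p-p'$, so that
$\norm{\Delta}\leq2q^{1/2}/k\leq q^{1/2}$. Since $\E\nabla\phi(\xi)=0$,
\[
\KL(f_p,f_{p'})=\E\{\phi(\xi+\Delta(U))-\phi(\xi)\}\leq\E\norm{\Delta(U)}^2/2\leq q/2.
\]
The function $F(u,v):=\Delta(u)^\top\nabla\phi(v-p'(u))$ is $C(q/k)^{1/2}$-Lipschitz
by~\eqref{Eq:Good}, and has mean zero under $f_{p'}$. Its mean under $f_p$ is
\[
\E\bigl[\Delta(U)^\top\{\nabla\phi(\xi+\Delta(U))-\nabla\phi(\xi)\}\bigr]
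\geq c\,\Pr(\norm{\xi}\leq5q^{1/2})\,\E\norm{\Delta(U)}^2\gtrsim\beta^2q.
\]
Hence $W_1^2(f_p,f_{p'})\gtrsim\beta^4qk$, as claimed.

Finally, $\norm{\Delta(\cdot)}$ is $2k^{-1/2}$-Lipschitz, and $\beta^2qk\geq128$ if $c_1$ is small
enough. By~\eqref{Eq:Sep} and the Gaussian Poincar\'e inequality,
$\E\norm{\Delta(U)}\geq\beta q^{1/2}/2$. Gaussian concentration then gives
$\Pr(\norm{\Delta(U)}<\beta q^{1/2}/4)\leq e^{-\beta^2qk/128}$. Now
\[
\int(f_pf_{p'})^{1/2}=\E\exp\Bigl\{\phi(\xi)-\tfrac12\phi\bigl(\xi+\tfrac12\Delta(U)\bigr)
-\tfrac12\phi\bigl(\xi-\tfrac12\Delta(U)\bigr)\Bigr\}.
\]
The exponent is never positive, and it is at most $-c\beta^2q$ outside an event of probability
at most $\epsilon:=e^{-q}+e^{-\beta^2qk/128}\leq1/2$. The integral is therefore at most
$\epsilon+(1-\epsilon)e^{-c\beta^2q}$, which gives the last two bounds.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{Thm:All} and~\ref{Thm:Smooth}]
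Take $k:=\lceil2\kappa\rceil+2$ for Theorem~\ref{Thm:All}, and $k:=\lceil\log_2(800n)\rceil$ for
Theorem~\ref{Thm:Smooth}. For large $d$, Proposition~\ref{Prop:Packing} applies. Moreover,
$q/(2k)$ is at least $d^{1/2}$ in the first case and at least $2$ in the second, so $M\geq800n$.
Let $f_0$ be uniformly distributed over the $N$ densities. Suppose that for every density $g$, at
most $m\leq e^q$ of them satisfy $\ell(f,g)\leq r$. Then Fano's inequality for lists (e.g.\ Duchi
and Wainwright, 2013) shows that for every estimator,
\[
\Pr\{\ell(f_0,\tilde f_n)\leq r\}\leq\frac{nq/2+\log2}{\log(N/m)}\leq\frac{400n}M\leq\frac12.
\]
We have $\dw(f,\cdot)\gtrsim W_1(f,\cdot)$ for each $f$ in the family. By the triangle inequality,
we can therefore take $m=1$ with $r=cd/(k^3\log^2k)$ for $\ell=\dw^2$, and with
$r=c\min\{1,d/(k^2\log k)\}$ for $\ell=\dhell^2$. This proves the Wasserstein and Hellinger lower
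bounds.

For $\ell=\KL$, let $x:=c_2d/(k^2\log k)$, which is large because $k\leq3d^{1/3}$, and let
$m:=\lfloor e^x/6\rfloor\leq e^q$. Given any $m$ densities $f_1,\ldots,f_m$ from the family,
partition $\R^d$ into sets $R_i$ on which $f_i$ is the largest. Then
\[
\int_{R_i^c}f_i\leq\sum_{j\neq i}\int(f_if_j)^{1/2}\leq\frac12.
\]
Any density $g$ has $\int_{R_i}g\leq1/m$ for some $i$, and the data processing inequality gives
$\KL(f_i,g)\geq\frac12\log m-\log2>x/4$ for this $i$. So fewer than $m$ members of the family
satisfy $\KL(f,g)\leq x/4$, and we can take $r=x/4$.
\end{proof}

\section*{References}
\begingroup
\small
\setlength{\parindent}{-1.5em}\setlength{\leftskip}{1.5em}\setlength{\parskip}{2pt}

\hspace*{-1.5em}Ambrosio, L., Gigli, N. and Savar\'e, G. (2008). \emph{Gradient Flows in Metric
Spaces and in the Space of Probability Measures}, 2nd edition. Birkh\"auser.

Birg\'e, L. (2006). Model selection via testing: an alternative to (penalized) maximum likelihood
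estimators. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 42, 273--325.

Bizeul, P. and Klartag, B. (2025). Entropy and learning of Lipschitz functions under log-concave
measures. Preprint.

Bobkov, S. and Madiman, M. (2011). The entropy per coordinate of a random vector is highly
constrained under convexity conditions. \emph{IEEE Trans. Inform. Theory}, 57, 4940--4954.

Cule, M., Samworth, R. and Stewart, M. (2010). Maximum likelihood estimation of a
multi-dimensional log-concave density. \emph{J. Roy. Statist. Soc. Ser. B}, 72, 545--607.

Duchi, J. C. and Wainwright, M. J. (2013). Distance-based and continuum Fano inequalities with
applications to statistical estimation. arXiv:1311.2669.

Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization
scheme. \emph{Geom. Funct. Anal.}, 23, 532--569.

Feng, O. Y., Guntuboyina, A., Kim, A. K. H. and Samworth, R. J. (2021). Adaptation in multivariate
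log-concave density estimation. \emph{Ann. Statist.}, 49, 129--153.

Giannopoulos, A. and Milman, E. (2014). $M$-estimates for isotropic convex bodies and their
$L_q$-centroid bodies. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math.,
2116. Springer.

Guan, Q. (2024). A note on Bourgain's slicing problem. arXiv:2412.09075.

Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density
estimation. \emph{Ann. Statist.}, 44, 2756--2779.

Kim, Y.-H. and Milman, E. (2012). A generalization of Caffarelli's contraction theorem via
(reverse) heat flow. \emph{Math. Ann.}, 354, 827--862.

Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars
Inveniendi Analytica}, Paper No. 4.

Klartag, B. and Lehec, J. (2025a). Affirmative resolution of Bourgain's slicing problem using
Guan's bound. \emph{Geom. Funct. Anal.}, 35.

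Klartag, B. and Lehec, J. (2025b). Isoperimetric inequalities in high-dimensional convex sets.
\emph{Bull. Amer. Math. Soc.}, 62.

Klartag, B. and Lehec, J. (2025c). Thin-shell bounds via parallel coupling. arXiv:2507.15495.

Klivans, A. R., O'Donnell, R. and Servedio, R. A. (2008). Learning geometric concepts via Gaussian
surface area. In \emph{Proc. 49th FOCS}.

Kontonis, V., Tzamos, C. and Zampetakis, M. (2019). Efficient truncated statistics with unknown
truncation. In \emph{Proc. 60th FOCS}.

Kontoyiannis, I. and Madiman, M. (2014). Sumset and inverse sumset inequalities for differential
entropy and mutual information. \emph{IEEE Trans. Inform. Theory}, 60, 4503--4514.

Kothari, P. K., Steinhardt, J. and Steurer, D. (2018). Robust moment estimation and improved
clustering via sum of squares. In \emph{Proc. 50th STOC}.

Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density
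estimation and bounded convex regression. arXiv:1903.05315.

Laurent, B. and Massart, P. (2000). Adaptive estimation of a quadratic functional by model
selection. \emph{Ann. Statist.}, 28, 1302--1338.

Lugosi, G. and Mendelson, S. (2019). Mean estimation and regression under heavy-tailed
distributions: a survey. \emph{Found. Comput. Math.}, 19, 1145--1190.

Mikulincer, D. and Shenfeld, Y. (2024). The Brownian transport map. \emph{Probab. Theory Related
Fields}, 190, 379--444.

Pisier, G. (1989). A new approach to several results of V. Milman. \emph{J. Reine Angew. Math.},
393, 115--131.

Samworth, R. J. (2025). Nonparametric inference under shape constraints: past, present and future.
arXiv:2509.26040.

Samworth, R. J. and Yuan, M. (2012). Independent component analysis via nonparametric maximum
likelihood estimation. \emph{Ann. Statist.}, 40, 2973--3002.

Seregin, A. and Wellner, J. A. (2010). Nonparametric estimation of multivariate
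convex-transformed densities. \emph{Ann. Statist.}, 38, 3751--3781.

Xu, M. and Samworth, R. J. (2021). High-dimensional nonparametric density estimation via symmetry
and shape constraints. \emph{Ann. Statist.}, 49, 650--672.

Yang, Y. (2000). Mixing strategies for density estimation. \emph{Ann. Statist.}, 28, 75--87.

Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of
convergence. \emph{Ann. Statist.}, 27, 1564--1599.

\endgroup
\end{document}
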